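\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\Fcal}{{\mathcal F}}
\newcommand{\Rcal}{{\mathcal R}}
\newcommand{\Mcal}{{\mathcal M}}
\newcommand{\Side}{{\rm Side}}
\newcommand{\Top}{{\rm Top}}
\newcommand{\lra}{\leftrightarrow}
\def\Reff{R_{\rm eff}}
\def\eps{\varepsilon}

\title{Subdiffusivity of random walk on critical percolation clusters in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that simple random walk on the incipient infinite cluster of bond
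percolation on $\bZ^d$ is subdiffusive for every $d\ge2$: its mean square
displacement after $n$ steps is at most $Cn^{1-\gamma}$, with
$\gamma=\gamma(d)>0$. This was known in the plane and in high dimensions. The
main step is a power-law upper bound on critical half-space arm probabilities,
valid in all dimensions. As an application, the diffusion constant of the
supercritical cluster vanishes at least as fast as a power of $p-p_c$.\\
{\it Key Words}: Random walk \,-\, Critical percolation \,-\, Incipient
infinite cluster \,-\, Subdiffusivity \,-\, Half-space percolation\\
{\it Running Head}: Subdiffusivity on critical clusters
\end{abstract}

\section{Introduction and Main results}
\subsection{Introduction}

Consider simple random walk $X$ on a cluster of Bernoulli bond percolation on
$\bZ^d$, $d\ge2$. Above the critical point $p_c$, the walk on the infinite
cluster converges to Brownian motion (\cite{DFGW,SS,BB,MP}). At $p_c$ it is
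expected to be slower than Brownian motion by a power of time, in every
dimension. This prediction is usually stated for the incipient infinite cluster
(IIC). It is the qualitative statement behind finer predictions such as the
Alexander--Orbach conjecture \cite{AO}. Kumagai and Misumi \cite{KM}, extending
\cite{BJKS}, showed how the exponents of the walk follow from estimates of volume
and effective resistance, and asked for estimates on the IIC in low dimensions.

Subdiffusivity has been proved at the two ends of the range of dimensions. For
$d=2$ it is a theorem of Kesten \cite{Kes2}. It was refined in \cite{DHS,GL},
and on the triangular lattice the walk is now known to have a scaling limit
\cite{DMMY}. In high dimensions the exponents are known exactly
(\cite{KN,HHH}), by methods that require mean-field behaviour; for the
nearest-neighbour model this is supplied by \cite{FH} when $d\ge11$. The
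slightly supercritical regime in high dimensions is studied in \cite{GHL}. To
our knowledge no power-law gain has been proved in the intermediate dimensions,
and in particular for $d=3$.

In this paper we prove that for every $d\ge2$ there is $\gamma>0$ such that,
on the IIC,
\begin{equation}\label{e:intro}
\bE\Big[\max_{i\le n}\|X_i\|^2\Big]\le C n^{1-\gamma}
\end{equation}
(Theorem \ref{t:main}). The same bound holds on large finite critical clusters,
uniformly in their size. We also show that the diffusion constant for $p>p_c$
is at most $C(p-p_c)^{c}$ (Theorem \ref{t:diff}).

Kesten's argument uses the sparseness of the backbone. It would work in any
dimension, given a power-law bound on the critical probability that the origin
is connected to distance $r$. This probability has recently been shown to tend
to zero in all dimensions (see \cite{OAI}), but we are not aware of a power-law
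rate. We go around this problem in two steps.

The first step is to show that it suffices to control arms that stay in a
\emph{half-space} (Proposition \ref{p:walk}). Here we combine the bound on the
backbone by disjoint arms, which goes back to \cite{Kes2,CC}, with the idea of
Ganguly and Lee \cite{GL} of deforming distances in a stationary way and
applying a martingale inequality.

The second and main step is a power-law bound for such arms (Theorem
\ref{t:arm}). Barsky, Grimmett and Newman \cite{BGN} proved that there is no
percolation in a half-space at $p_c$. Their construction, like that of
\cite{BG}, restarts the cluster from completely open patches called seeds. Such
a patch has probability exponentially small in its area, which is too small to
give a power law. We take instead as a seed any local configuration from which
a long arm is very likely. If arm probabilities decay slowly, a second moment
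computation shows that every cluster which advances through enough levels meets
such a seed (Lemma \ref{l:seed}). The square-root trick and the steering that
we then use are adapted from \cite{BGN}. Neither \cite{BGN} nor \cite{OAI} is
used as an input.

In the next subsection we set up the notation and state the main results.
Section 2 gives the application to the diffusion constant and to effective
resistance. The main results are proved in Section 3.

\subsection{Framework and Main results}

Fix $d\ge2$. Constants $c,C$ are positive and depend only on $d$, unless stated
otherwise. Put $\|x\|=\max_i|x_i|$ and $B(R)=\{x\in\bZ^d:\|x\|\le R\}$. Under
$\bP_p$ each nearest-neighbour edge is open with probability $p$, independently.
Let $\theta(p)$ be the probability that the cluster of $0$ is infinite, and
$p_c=\inf\{p:\theta(p)>0\}$. We use the Harris and BK inequalities as stated in
\cite[Chapter 2]{Gri}.

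Under $\bP_{p,q}$ each vertex is in addition \emph{green} with probability
$q\in[0,1]$, independently of everything else. Write $x\lra *$ if the cluster
of $x$ is infinite or contains a green vertex. When $q>0$ or $p>p_c$, put
\[
\bQ_{p,q}=\bP_{p,q}(\,\cdot\mid 0\lra *).
\]
Thus $\bQ_{p,0}$ conditions the origin to lie in the infinite cluster, and
$\bQ_{p_c,q}$ favours critical clusters with at least about $1/q$ vertices.

\begin{defn}\label{d:iic}
\emph{An \emph{IIC measure} is a weak limit point of the law of the edge
configuration under $\bQ_{p,q}$, as $(p,q)\to(p_c,0)$ with $p\ge p_c$.}
\end{defn}

IIC measures exist by compactness, and our results hold for all of them. The
choice $q=0$, $p\downarrow p_c$ is one of Kesten's constructions \cite{Kes1}.
Under an IIC measure the cluster of $0$ is a.s.\ infinite. Indeed, under
$\bQ_{p,q}$ with $q>0$ it has at most $K$ vertices with probability at most
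$Kq/\bP_{p_c,q}(0\lra*)$. This tends to $0$ because the mean cluster size at
$p_c$ is infinite (see \cite{Gri}).

Let $\mu_x$ be the number of open edges at $x$. Given the configuration
$\omega$, let $(X_n,P^x_\omega)$ be simple random walk along the open edges; it
stays put at an isolated vertex. Set
\[
p^\omega_n(x,y)=\frac{P_\omega^x(X_n=y)}{\mu_y},\qquad
Y_n=\max_{i\le n}\|X_i\|,\qquad \tau_R=\min\{n:X_n\notin B(R)\}.
\]
We write $\bQ[\,\cdot\,]$ for expectation under a measure $\bQ$.

We use two kinds of half-space. A \emph{height function} is a linear function
$\nu(x)=\pm x_i$ (type 1) or $\nu(x)=\pm x_i\pm x_j$ with $i\ne j$ (type 2). It
is integer valued and changes by at most $1$ along an edge. The sets
$\{\nu=h\}$ are its \emph{levels}. For an integer $r\ge0$ let
\[
B_\nu(r)=B(r)\cap\{\nu\ge0\},\qquad
A_\nu(r)=\big\{0\text{ is connected in }B_\nu(r)\text{ to }\{\|x\|=r\}\big\}.
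\]
By symmetry $\pi_\nu(r)=\bP_p(A_\nu(r))$ depends only on the type of $\nu$. We
denote its two values by $\pi_1(r)$ and $\pi_2(r)$, and put
$\pi_*=\pi_1\wedge\pi_2$. We write $\pi^p_i$ when the value of $p$ matters.

Our first result says that arms which decay too slowly force percolation.

\begin{prop}\label{p:crit}
There exist $\eps_0>0$ and $N_0<\infty$, depending only on $d$, with the
following property. Let $p\in(0,1)$ and $N\ge N_0$, and suppose that
\begin{equation}\label{e:slow}
\pi_i(g)\le\Big(\frac{N+1}{g+1}\Big)^{\eps_0}\pi_i(N)
\qquad\text{for all }0\le g\le N\text{ and }i=1,2.
\end{equation}
Then $\theta(p)>0$.
\end{prop}

\begin{theorem}\label{t:arm}
Let $\alpha=\eps_0/2$. For all $p\le p_c$ and $r\ge1$,
\[
\pi_1(r)\pi_2(r)\le Cr^{-2\alpha},\qquad\text{and hence}\qquad
\pi_*(r)\le Cr^{-\alpha}.
\]
\end{theorem}

The link with the walk is the following inequality, which holds at every $p$.

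\begin{prop}\label{p:walk}
Suppose $q>0$ or $p>p_c$. Then for all integers $n,r\ge1$,
\[
\bQ_{p,q}\big[E^0_\omega Y_n^2\big]\le C\big(r^2+n\,\pi^p_*(r)\big).
\]
\end{prop}

\begin{theorem}\label{t:main}
Let $d\ge2$ and $\gamma=\alpha/(2+\alpha)$.\\
(I) Let $\bQ$ be an IIC measure, or $\bQ=\bQ_{p_c,q}$ with $q\in(0,1]$. Then
\[
\bQ\big[E^0_\omega Y_n^2\big]\le Cn^{1-\gamma}\qquad\text{for all }n\ge1.
\]
(II) Let $\bQ$ be an IIC measure. For $\bQ$-a.e.\ $\omega$ the following hold.\\
(a) $P^0_\omega$-a.s., $Y_n\le n^{1/2-\gamma/4}$ for all large $n$.\\
(b) $P^0_\omega$-a.s., $\tau_R\ge R^{2+\gamma}$ for all large $R$.\\
(c) $p^\omega_{2n}(0,0)\ge c\,n^{-d/2+d\gamma/4}$ for all large $n$.
\end{theorem}

\begin{rem}
(1) We make no attempt to evaluate $\gamma$. The theorem does not determine the
spectral dimension, and does not decide the Alexander--Orbach conjecture in low
dimensions.\\
(2) Theorem \ref{t:arm} bounds the product $\pi_1\pi_2$. We do not prove a power
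law for each factor. Half-spaces of type 2 are needed at one place, to make a
path turn (Step 2 of Lemma \ref{l:flat}).\\
(3) The conditioning in $\bQ_{p,q}$ is on a property of the cluster which does
not refer to its root, and this is used in Proposition \ref{p:walk}. Other
constructions of the IIC are covered whenever they agree with one in Definition
\ref{d:iic}.
\end{rem}

\section{Application: Diffusion constant and resistance}

Let $p>p_c$. By \cite{SS,BB,MP}, for $\bQ_{p,0}$-a.e.\ $\omega$ the vector
$X_n/\sqrt n$ converges in law to a centred Gaussian vector. Its covariance is
$\mathsf D(p)$ times the identity, with $\mathsf D(p)>0$ deterministic. The
slowing down of the walk at $p_c$ is already visible in this constant.

\begin{theorem}\label{t:diff}
For every $d\ge2$ and $p>p_c$,
\[
\mathsf D(p)\le C(p-p_c)^{\alpha/(d+\alpha)}.
\]
\end{theorem}

\proof
Fatou's lemma and Proposition \ref{p:walk} give $\mathsf D(p)\le C\pi^p_*(r)$
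for every $r\ge1$. The event $A_\nu(r)$ depends on at most $Cr^d$ edges. The
monotone coupling of $\bP_p$ and $\bP_{p_c}$ and Theorem \ref{t:arm} therefore
give
\[
\pi^p_*(r)\le Cr^{-\alpha}+Cr^d(p-p_c).
\]
Take $r=\lceil(p-p_c)^{-1/(d+\alpha)}\rceil$. \qed

\medskip
Next regard each open edge as a unit resistor. In the full lattice the
conductance across an annulus of size $R$ is of order $R^{d-2}$. At $p_c$ it is
smaller by a power.

\begin{prop}
For all $R\ge1$,
\[
\bE_{p_c}\big[\Reff(B(R),B(4R)^c)^{-1}\big]\le CR^{d-2-\alpha}.
\]
\end{prop}

\proof
We may assume $R\ge8$. Put $r=\lfloor R/8\rfloor$, and let $\nu$ range over the
height functions of a type for which $\pi_\nu(r)=\pi_*(r)$. Then
$\|x\|\le\max_\nu\nu(x)\le2\|x\|$. Let $f_\nu$ be the function of Lemma
\ref{l:height} below with $q=1$, so that it is defined at every vertex. Put
$F=\max_\nu f_\nu$. Then $F\le5R/2$ on $B(R)$ and $F\ge7R/2$ outside $B(4R)$.
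So $1\wedge(F/R-5/2)_+$ is an admissible potential. Only the $O(R^d)$ edges
meeting $B(4R)$ contribute to its energy. By Lemma \ref{l:height}, each
contributes at most $C\pi_*(r)R^{-2}$ in expectation. Now apply Theorem
\ref{t:arm}. \qed

\section{Proof of the main results}

In Section \ref{s:seed} we introduce seeds and show that they are easy to find.
In Section \ref{s:perc} we use them to build an infinite cluster, which proves
Proposition \ref{p:crit} and Theorem \ref{t:arm}. The random walk is treated in
Section \ref{s:walk}, which depends on the earlier parts only through Theorem
\ref{t:arm}.

\subsection{Seeds}\label{s:seed}

Suppose that Proposition \ref{p:crit} is false. Then there is a sequence of
triples $(p,N,\eps)$, with $N\to\infty$ and $\eps\to0$, such that
$\theta(p)=0$ and (\ref{e:slow}) holds with $\eps$ in place of $\eps_0$. Until
the end of the proof of that proposition, all quantities depend on the index of
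this sequence, which we suppress. Limits, $o(1)$ and ``with high probability''
refer to this sequence. We will pass to a subsequence finitely many times.

Choose integers $M\to\infty$ with $M\le N^{1/4}\wedge\eps^{-1}$, and put
\[
k=\lfloor N/M^3\rfloor,\qquad m=Mk,\qquad r=2M^2k.
\]
The ratios $k/m$, $m/r$ and $r/N$ tend to $0$, and $((N+1)/k)^\eps\to1$. We
have $\sum_{g=1}^kg^{-\eps}\le2k^{1-\eps}$ once $\eps\le1/2$, and
$\pi_\nu(N)\le\pi_\nu(k)$. So (\ref{e:slow}) gives, for every height function
$\nu$ and far enough along the sequence,
\begin{equation}\label{e:good}
\pi_\nu(N)\ge(1-o(1))\pi_\nu(k),\qquad
\sum_{g=0}^{k-1}\pi_\nu(g)\le3k\,\pi_\nu(k).
\end{equation}

An edge is said to lie in a set if both its endpoints do. For an event $E$, we
write $x+E$ for its translate by $x$.

\begin{defn}\label{d:seeded}
\emph{Let $E$ be an increasing event determined by the edges in $B_\nu(\ell)$,
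for some $\ell\ge k$. We say that $E$ is \emph{$\nu$-seeded} if there is a set
$\Xi\subset A_\nu(k)$ of configurations of the edges in $B_\nu(k)$ such that
\[
\liminf\frac{\bP(\Xi)}{\pi_\nu(k)}>0\qquad\text{and}\qquad
\max_{\xi\in\Xi}\bP(E^c\mid\xi)\to0 .
\]
The elements of $\Xi$ are called \emph{seeds} for $E$.}
\end{defn}

If $E$ is $\nu$-seeded, then its image under a symmetry of the lattice fixing
$0$ is seeded for the image of $\nu$.

\begin{lemma}\label{l:root}
(a) $A_\nu(N)$ is $\nu$-seeded.\\
(b) Let $J$ be fixed and let $E_1,\dots,E_J$ be increasing events, each
determined by finitely many edges in $\{\nu\ge0\}$. If their union contains a
$\nu$-seeded event, then along a subsequence one of them is $\nu$-seeded.
\end{lemma}

\proof
(a) By (\ref{e:good}), $\delta=1-\pi_\nu(N)/\pi_\nu(k)\to0$. Let $\Xi$ consist
of the $\xi\in A_\nu(k)$ with $\bP(A_\nu(N)^c\mid\xi)\le\sqrt\delta$. Markov's
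inequality gives $\bP(\Xi)\ge(1-\sqrt\delta)\pi_\nu(k)$.

(b) Let $\Xi$ be a set of seeds for an event $E\subset\bigcup_iE_i$, and put
$\delta=\max_{\xi\in\Xi}\bP(E^c\mid\xi)$. The measure $\bP(\cdot\mid\xi)$ is a
product measure, so the Harris inequality gives
$\prod_i\bP(E_i^c\mid\xi)\le\delta$ for $\xi\in\Xi$. Hence the sets
$\Xi_i=\{\xi\in\Xi:\bP(E_i^c\mid\xi)\le\delta^{1/J}\}$ cover $\Xi$. One of them
has probability at least $\bP(\Xi)/J$. \qed

\medskip
Given $\nu$, let $\Fcal_h$ be generated by the edges with at least one endpoint
in $\{\nu<h\}$. If $\nu(x)=h$, the edges in $x+B_\nu(\ell)$ are independent of
$\Fcal_h$. To \emph{freeze} a set of edges is to condition on their states. The
next lemma is the key estimate.

\begin{lemma}\label{l:seed}
Let $E$ be $\nu$-seeded and determined by the edges in $B_\nu(\ell)$, and fix
$c>0$. Let $W\subset\bZ^d$ have finitely many points on each level, with $\nu$
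bounded below on $W$. Let $\Rcal\subset W$ be a random set such that
$\{x\in\Rcal\}\in\Fcal_{\nu(x)}$ for each $x$. Freeze any set of edges, none of
which lies in a set $x+B_\nu(\ell)$ with $x\in W$. Then
\[
\bP\big(\Rcal\text{ meets at least $cm$ levels, and $x+E$ fails for every }
x\in\Rcal\big)=o(1),
\]
uniformly in $W$, $\Rcal$, the frozen edges and their states.
\end{lemma}

\proof
Let $\Xi$ be a set of seeds for $E$, and put $\rho=\bP(\Xi)$ and
$n=\lceil cm\rceil$. Let $h_1<h_2<\cdots$ be the levels met by $\Rcal$, with
$h_i=\infty$ if there are fewer than $i$ of them. These are stopping times for
$(\Fcal_h)$. If $h_i<\infty$, let $x_i$ be the lexicographically first point of
$\Rcal$ on level $h_i$. Given $\Fcal_{h_i}$, the edges in $x_i+B_\nu(\ell)$
then have their original law. Put
\[
J_i=1_{\{h_i<\infty\}},\qquad I_i=J_i\,1_{x_i+\Xi},\qquad
\Sigma=\sum_{i=1}^n(I_i-\rho J_i).
\]
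We have $\bE[I_j-\rho J_j\mid\Fcal_{h_j}]=0$ and $\bE(I_j-\rho J_j)^2\le\rho$.
For $i<j$, the variable $J_i$ is $\Fcal_{h_j}$-measurable, so
\begin{equation}\label{e:cross}
\bE\big[(I_i-\rho J_i)(I_j-\rho J_j)\big]=\bE\big[I_i(I_j-\rho J_j)\big].
\end{equation}

On $x_i+B_\nu(g)$ we have $\nu\le h_i+2g$, while $h_j\ge h_i+j-i$. So on
$\{h_j<\infty\}$ the edges in $x_i+B_\nu(g)$ are known at time $h_j$ whenever
$2g<j-i$. If $j-i>2k$, this applies with $g=k$, and (\ref{e:cross}) vanishes.
If $j-i\le2k$, take $g=\lfloor(j-i-1)/2\rfloor\le k-1$. Since
$\Xi\subset A_\nu(g)$, (\ref{e:cross}) is at most
\[
\bE\big[J_i1_{x_i+A_\nu(g)}\,I_j\big]
=\rho\,\bE\big[J_j1_{x_i+A_\nu(g)}\big]\le\rho\,\pi_\nu(g).
\]
Each $g$ arises from two values of $j-i$, and $\pi_\nu(0)=1$. By
(\ref{e:good}),
\[
\bE\Sigma^2\le n\rho+4n\rho\sum_{g=0}^{k-1}\pi_\nu(g)\le15\,nk\rho\,\pi_\nu(k).
\]
Chebyshev's inequality now gives
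\[
\bP\Big(J_n=1,\ \sum_{i\le n}I_i<\frac{n\rho}2\Big)
\le60\,\frac kn\,\frac{\pi_\nu(k)}{\rho}=o(1).
\]

Let $\delta=\max_{\xi\in\Xi}\bP(E^c\mid\xi)$. The number of $i\le n$ for which
$I_i=1$ and $x_i+E$ fails has mean at most $n\rho\delta$. So it is less than
$n\rho/2$, except with probability $2\delta=o(1)$. Outside these two
exceptional events, $J_n=1$ implies that $x_i+E$ holds for some $i$. \qed

\subsection{Proof of Proposition \ref{p:crit} and Theorem \ref{t:arm}}
\label{s:perc}

Let $S,D\subset\bZ^d$. A vertex $x$ is a \emph{$\nu$-record from $S$ in $D$} if
some open path in $D$ goes from $S$ to $x$ and has $\nu<\nu(x)$ at all its
other vertices. This event is increasing and belongs to $\Fcal_{\nu(x)}$. So
Lemma \ref{l:seed} applies to the set of records lying in a given set $W$. An
open path from $S$ in $D$ produces a record at its first visit to each level
above its starting level.

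For the height function $x_d$, call $x_1,\dots,x_{d-1}$ the \emph{lateral}
coordinates. In the brick $T(a,b)=[-a,a]^{d-1}\times[0,b]$ define
\begin{align*}
\Side(a,b)&=\big\{0\text{ is connected in }T(a,b)\text{ to }
 \{\textstyle\max_{i<d}|x_i|=a\}\big\},\\
\Top(a,b)&=\big\{0\text{ is connected in }T(a,b)\text{ to }\{x_d=b\}\big\}.
\end{align*}
We first show that the side of a flat brick can be reached from a seed.

\begin{lemma}\label{l:flat}
Along a subsequence, $\Side(9s,s)$ is $x_d$-seeded for $s=r$ or for $s=630r$.
\end{lemma}

\proof
Put $a=9r$ and $b=10a$. We have $A_{x_d}(N)\subset\Side(a,r)\cup\Top(a,r)$. By
Lemma \ref{l:root}, we may therefore assume that $\Top(a,r)$ is seeded. We will
steer the cluster upwards, turn it, and then steer it horizontally.

\smallskip\noindent
{\it Step 1: moving along a line.}
For $\sigma\in\{\pm1\}^{d-1}$, consider the $x_d$-records from $0$ in $T(a,r)$
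that satisfy $\sigma_ix_i\ge0$ for all $i<d$. Let $U_\sigma$ be the event that
they meet at least $m$ levels in $[r/2,r]$. On $\Top(a,r)$ every level in
$[r/2,r]$ carries a record, and $r/2\ge2^{d-1}m$. So
$\Top(a,r)\subset\bigcup_\sigma U_\sigma$. By Lemma \ref{l:root}(b) one
$U_\sigma$ is seeded, and by reflection they all are.

Let $\nu=\pm x_j$ and fix a lattice line parallel to the $x_j$-axis. Let $Z(w)$
be the set of points within distance $w$ of this line, for the norm
$\|\cdot\|$. Let $w\ge a$ and $t\ge0$, and let $D$ contain
$Z(w+a)\cap\{\nu\ge0\}$. Denote by $K(t)$ the event that the $\nu$-records from
$0$ in $D$ which lie in $Z(w)$ meet at least $m$ levels in $[t,\infty)$. We
claim that
\begin{equation}\label{e:straight}
\bP\big(K(t)\setminus K(t+r/2)\big)=o(1),
\end{equation}
also when any edges outside $Z(w+a)\cap\{\nu\ge t\}$ are frozen.

To see this, split $Z(w)\cap\{\nu\ge t\}$ into $2^{d-1}$ parts, according to
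the signs of the lateral coordinates measured from the line. On $K(t)$, the
records in one of the parts meet at least $2^{1-d}m$ levels. Apply Lemma
\ref{l:seed} to each part, using the image of $U_\sigma$ whose signs are
opposite to those of the part. Outside an event of probability $o(1)$, this
event occurs at some record $x$. It gives $\nu$-records from $x$ on $m$ levels,
all at least $t+r/2$, by paths in $Z(w+a)\cap\{\nu\ge t\}$. These are also
records from $0$ in $D$. They lie in $Z(w)$, because $a\le w$ and the signs are
opposite. This proves (\ref{e:straight}).

\smallskip\noindent
{\it Step 2: turning.}
Put $u=x_1+x_d$. On $A_u(N)$, the origin is connected in $B_u(b)$ to one of the
$2d$ faces $\{\pm x_j=b\}$. By Lemma \ref{l:root}, one of these $2d$ events is
$u$-seeded. Exchanging $x_1$ and $x_d$ preserves $u$, so we may take $j\ne d$.
Call this event $A'$, and write its face as $\{\nu'=b\}$, where $\nu'=\pm x_j$.

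Fix $\sigma$, and freeze the edges in $B_{x_d}(k)$ in the state of a seed $\xi$
for $U_\sigma$. In the rest of the proof, all estimates are conditional on $\xi$
and uniform in $\xi$. Let $D_1=[-2a,2a]^{d-1}\times[0,\infty)$. Use Step 1 with
the $x_d$-axis, $w=a$ and $D=D_1$. Since $U_\sigma\subset K(r/2)$, a bounded
number of applications of (\ref{e:straight}) shows that $0$ is connected in
$D_1$ to $\{x_d\ge6b\}$ with high probability.

On that event, the $u$-records from $0$ in $D_1$ meet every level of $u$ in
$[4b,4b+r]$. Since $|x_1|\le2a$ on $D_1$, these records satisfy
$3b\le x_d\le5b$, and the paths defining them stay in $\{x_d\le5b\}$. Apply
Lemma \ref{l:seed} with $W=D_1\cap\{4b\le u\le4b+r\}$ and the event $A'$. The
sets $x+B_u(b)$ lie in $\{x_d\ge2b\}$, away from the frozen edges. So with high
probability $x+A'$ holds at one of these records.

Let $Z(\cdot)$ now refer to the line through $(0,\dots,0,4b)$ parallel to the
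$x_j$-axis. The event $x+A'$ extends the path from $0$ to $x$, inside $Z(2b)$,
until it reaches $\{\nu'\ge b-2a\}=\{\nu'\ge8a\}$. On $D_1$ we have
$\nu'\le2a$. So the first visits of the extended path to the levels of $\nu'$
in $(2a,8a]$ occur in $Z(2b)$. Thus $K(2a)$ holds with high probability for
$\nu=\nu'$, $w=2b$ and $D=\{0\le x_d\le7b\}$.

\smallskip\noindent
{\it Step 3: reaching the side.}
The set $Z(2b+a)$ lies in $D$ and avoids the frozen edges. Apply
(\ref{e:straight}) a bounded number of times. With high probability, $0$ is
connected in $D$ to $\{\nu'\ge63b\}$. Stop the path when a lateral coordinate
first reaches $63b$ in absolute value. This shows that $\Side(63b,7b)$ holds.
So the seeds for $U_\sigma$ are also seeds for $\Side(9s,s)$, with
$s=7b=630r$. \qed

\medskip\noindent
\emph{Proof of Proposition \ref{p:crit}.}
Let $s$ be as in Lemma \ref{l:flat}. We build paths which move alternately in
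the directions $e_1$ and $e_2$. The remaining coordinates, if any, will be kept
bounded at the points where the direction changes.

\smallskip\noindent
{\it Step 1: the elementary move.}
Take $x_2$ as the height function, so that the lateral coordinates are $x_1$
and $x_l$, $l\ge3$. Let $t\in\{2s,3s,\dots,8s\}$ and let
$\sigma=(\sigma_l)_{l\ge3}$ be a vector of signs. Consider the $x_1$-records
from $0$ in the brick
\[
\{0\le x_2\le s,\ |x_i|\le t+s\text{ for }i\ne2\}
\]
that satisfy $\sigma_lx_l\ge0$ for $l\ge3$. Let $E_{t,\sigma}$ be the event
that they meet at least $m$ levels of $x_1$ in $[t,t+s]$.

A path which realizes the side event of Lemma \ref{l:flat}, for the height
function $x_2$, reaches a lateral face of this brick before leaving it. On the
way it makes records on $s+1\ge2^{d-2}m$ consecutive levels next to that face.
So the side event is covered by the images of $E_{t,\sigma}$ under signed
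permutations of the lateral coordinates. By Lemma \ref{l:root}(b) and symmetry,
every $E_{t,\sigma}$ is $x_2$-seeded.

\smallskip\noindent
{\it Step 2: gates.}
For $P=(P_1,P_2)\in s\bZ^2$, define the window
\[
W(P)=\{0\le x_1-P_1\le3s,\ \ 0\le x_2-P_2\le2s,\ \ |x_l|\le9s\text{ for }l\ge3\},
\]
and put $S=W(0)$. Let $G^2(P)$ be the event that the $x_2$-records from $S$ in
$\{x_1\le P_1+3s\}$ which lie in $W(P)$ meet at least $m$ levels. Define
$G^1(P)$ in the same way, with the roles of the first two coordinates exchanged
and the same source $S$. Every point of $S$ is trivially a record, so $G^2(0)$
always holds. We claim that, for $\lambda\in\{4s,8s\}$,
\begin{equation}\label{e:gate}
\bP\big(G^2(P)\setminus G^1(P+\lambda e_1)\big)=o(1),\qquad
\bP\big(G^1(P)\setminus G^2(P+\lambda e_2)\big)=o(1).
\end{equation}
These bounds are uniform in $P$. They remain valid when we freeze any edges not
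lying in the $9s$-neighbourhood of the window of the first event.

By symmetry it is enough to prove the first bound; the position of $S$ plays no
role. Cover $W(P)$ by $3\cdot2^{d-2}$ parts. A part is specified by an interval
$js\le x_1-P_1\le(j+1)s$, with $j\in\{0,1,2\}$, and by the signs of the $x_l$,
$l\ge3$. On $G^2(P)$, the records in one of the parts meet at least
$m/(3\cdot2^{d-2})$ levels. Apply Lemma \ref{l:seed} to each part, using
$E_{t,\sigma}$ with $t=\lambda-js$ and with $\sigma$ opposite to the signs of
the part. Outside an event of probability $o(1)$, we find a record $x$ at which
$x+E_{t,\sigma}$ holds.

This gives $x_1$-records $y$ from $x$, on at least $m$ levels, such that
\[
0\le y_1-(P_1+\lambda)\le2s,\qquad 0\le y_2-P_2\le3s,\qquad |y_l|\le9s\quad(l\ge3).
\]
These are the inequalities defining the window of $G^1(P+\lambda e_1)$. The path
from $S$ to $x$ lies in $\{x_1\le P_1+3s,\ x_2\le P_2+2s\}$, and
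$P_1+3s<y_1$. The path from $x$ to $y$ lies in $\{x_2\le P_2+3s\}$. So each $y$
is an $x_1$-record from $S$ in $\{x_2\le P_2+3s\}$, and $G^1(P+\lambda e_1)$
holds. This proves (\ref{e:gate}).

\smallskip\noindent
{\it Step 3: a contour argument.}
Put $L=4s$. For $z\in\bZ^2$ let $G_z=G^2(Lz)$ and
\[
F_z=G_z\setminus\big(G_{z+(1,1)}\cap G_{z+(2,1)}\big).
\]
The event $F_z$ is determined by the edges in the quadrant
\[
Q_z=\{x_1\le L(z_1+3),\ x_2\le L(z_2+2)\}.
\]
Let $\Lambda_z=\{|x_1-Lz_1|\le5L,\ |x_2-Lz_2|\le5L\}$. Four applications of
(\ref{e:gate}) show that there is a deterministic $\eta=o(1)$ such that
\begin{equation}\label{e:cond}
\bP\big(F_z\bigm|\text{the edges not lying in }\Lambda_z\big)\le\eta
\qquad\text{for all }z.
\end{equation}

Suppose $\|z-z'\|\ge9$ and $z_1+z_2\ge z_1'+z_2'$. Then $z_1\ge z_1'+9$ or
$z_2\ge z_2'+9$, so $\Lambda_z\cap Q_{z'}=\emptyset$. Any finite set
$\mathcal Z\subset\bZ^2$ has at least $|\mathcal Z|/81$ points in one residue
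class modulo $9$. Order these points by $z_1+z_2$ and apply (\ref{e:cond}) to
them in turn, starting with the last. This gives
\begin{equation}\label{e:prod}
\bP\Big(\bigcap_{z\in\mathcal Z}F_z\Big)\le\eta^{|\mathcal Z|/81}.
\end{equation}

Identify $(i,j)\in\bZ_+^2$ with $z=i(1,1)+j(2,1)$. Let
$\mathcal K\subset\bZ_+^2$ be the set of points that can be reached from
$(0,0)$ by unit steps to the right or upwards, through points at which $G_z$
holds. Suppose $\mathcal K$ is finite, and consider the union of the unit
squares centred at its points. Its outer boundary is a closed polygon around
the origin, of some length $n\ge4$. Half of the edges of this polygon separate
a point of $\mathcal K$ from its right or upper neighbour. At such a point of
$\mathcal K$ the event $F_z$ holds, and each point accounts for at most two of
these edges. So $F_z$ holds on a set of at least $n/4$ points determined by the
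polygon. There are at most $n3^n$ polygons of length $n$. By (\ref{e:prod}),
\[
\bP(\mathcal K\text{ is finite})\le\sum_{n\ge4}n3^n\eta^{n/324}=o(1).
\]

If $\mathcal K$ is infinite, the finite set $S$ is connected to infinitely many
vertices. Hence $\theta(p)>0$ far along the subsequence. This contradicts the
choice of the sequence. \qed

\medskip\noindent
\emph{Proof of Theorem \ref{t:arm}.}
Let $0<p<p_c$ and $r\ge1$, and put $\Pi=\pi_1\pi_2$. Let $N\in\{0,\dots,r\}$
maximize $(N+1)^{\eps_0}\Pi(N)$. For $g\le N$, both ratios $\pi_i(g)/\pi_i(N)$
are at least $1$, and their product is at most $((N+1)/(g+1))^{\eps_0}$. So
(\ref{e:slow}) holds. Since $\theta(p)=0$, Proposition \ref{p:crit} gives
$N<N_0$. Therefore
\[
(r+1)^{\eps_0}\Pi(r)\le(N+1)^{\eps_0}\Pi(N)\le(N_0+1)^{\eps_0}.
\]
The function $\Pi(r)$ is a polynomial in $p$, so the bound extends to all
$p\in[0,p_c]$. \qed

\subsection{Proof of Proposition \ref{p:walk} and Theorem \ref{t:main}}
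\label{s:walk}

The parameters of the last two subsections are no longer in use. We fix $p$
and $q$, and deform a height function so that it is constant across most edges.

\begin{lemma}\label{l:height}
Let $\nu$ be a height function and $r\ge1$. There is a random function
$f=f_\nu$ on $\{x:x\lra*\}$ with the following properties.\\
(a) $|f-\nu|\le4r$, and $f-\nu$ is covariant under translations of the
configuration.\\
(b) $|f(x)-f(y)|\le1$ if $\{x,y\}$ is an open edge.\\
(c) For every edge $\{x,y\}$ of $\bZ^d$,
\[
\bP_{p,q}\big(\{x,y\}\text{ is open},\ x\lra*,\ f(x)\ne f(y)\big)
\le2\pi_\nu(r)\,\bP_{p,q}(0\lra*).
\]
\end{lemma}

\proof
Write $\circ$ for disjoint occurrence. For $t\in\bZ$, let $\Delta_t$ be the set
of open edges $\{x,y\}$ with $\nu(x)=t$ and $\nu(y)=t+1$ for which
\[
\big(x+A_{-\nu}(r)\big)\circ\{y\lra*\}\qquad\text{or}\qquad
\big(y+A_\nu(r)\big)\circ\{x\lra*\}
\]
holds. The sets $\Delta_t$ are disjoint. By the BK inequality, a given edge
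belongs to $\bigcup_t\Delta_t$ with probability at most
$2\pi_\nu(r)\bP_{p,q}(0\lra*)$. (To apply the inequality, replace connection to
infinity by connection to the boundary of a large box, and take a limit.)

Let $\Gamma$ be a self-avoiding open path from $\{\nu\le t-2r\}$ to
$\{\nu\ge t+1+2r\}$, in a cluster connected to $*$. We claim that $\Gamma$ uses
an edge of $\Delta_t$. Let $(x,y)$ and $(x',y')$ be its first and last steps
from level $t$ to level $t+1$. The part of $\Gamma$ up to $x$ realizes
$x+A_{-\nu}(r)$, and the part from $y'$ onwards realizes $y'+A_\nu(r)$. Choose
an open path from $\Gamma$ to a green vertex or to infinity which meets
$\Gamma$ only at its first vertex $z$.

If $z$ comes after $x$ on $\Gamma$, then $y$ is connected to $*$ through $z$
without using the part of $\Gamma$ up to $x$. So $\{x,y\}\in\Delta_t$.
Otherwise $x'$ is connected to $*$ through $z$ without using the part of
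$\Gamma$ from $y'$ onwards. So $\{x',y'\}\in\Delta_t$. The claim follows.

For $x\lra*$, let $\chi_t(x)$ be the indicator that $x$ is joined to
$\{\nu\ge t+1+2r\}$ by an open path avoiding $\Delta_t$. Clearly $\chi_t(x)=1$
if $\nu(x)\ge t+1+2r$. By the claim, $\chi_t(x)=0$ if $\nu(x)\le t-2r$. Put
\[
f(x)=\nu(x)+\sum_{t\in\bZ}\big(\chi_t(x)-1_{\{\nu(x)>t\}}\big).
\]
At most $4r$ terms are nonzero, which gives (a). Moreover
$f(y)-f(x)=\sum_t(\chi_t(y)-\chi_t(x))$. Along an open edge, $\chi_t$ can change
only if the edge is in $\Delta_t$. This gives (b) and (c). \qed

\medskip\noindent
\emph{Proof of Proposition \ref{p:walk}.}
Let $\tilde\bE$ denote integration with respect to the finite measure
$\mu_0\,d\bQ_{p,q}\,dP^0_\omega$. Its total mass is at most $2d$. Since $Y_n=0$
when $\mu_0=0$, it is enough to bound $\tilde\bE Y_n^2$. The measure
$\bP_{p,q}$ is translation invariant, and $\{0\lra*\}$ is a property of the
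cluster. Hence, under $\tilde\bE$, the environment seen from the walk, together
with the steps of the walk, is stationary and reversible (see \cite{DFGW}).

We use the forward--backward martingale decomposition of \cite{LZ}, in the
discrete form of \cite{NPSS}. Let $f$ be as in Lemma \ref{l:height}, and put
$\beta(x)=E^x_\omega[f(X_1)-f(x)]$, so that $|\beta|\le1$. For $0\le i\le n$
define
\begin{align*}
\Mcal_i&=f(X_i)-f(X_0)-\sum_{j<i}\beta(X_j),\\
\Mcal'_i&=f(X_{n-i})-f(X_n)-\sum_{j<i}\beta(X_{n-j}).
\end{align*}
Then $\Mcal$ is a martingale. By reversibility and Lemma \ref{l:height}(a),
$\Mcal'$ has the same law as $\Mcal$. A direct computation gives
\begin{equation}\label{e:fb}
2\big(f(X_i)-f(X_0)\big)=\Mcal_i-\Mcal'_n+\Mcal'_{n-i}+\beta(X_0)-\beta(X_i).
\end{equation}
By stationarity and Lemma \ref{l:height}(b),(c),
\[
\tilde\bE\Mcal_n^2\le n\,\tilde\bE\big(f(X_1)-f(X_0)\big)^2
=n\,\bQ_{p,q}\Big[\sum_{y:\,\{0,y\}\text{ open}}(f(y)-f(0))^2\Big]
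\le4dn\,\pi_\nu(r).
\]
Doob's inequality, (\ref{e:fb}) and the bound $|f-\nu|\le4r$ now give
\[
\tilde\bE\max_{i\le n}\nu(X_i)^2\le C\big(r^2+n\pi_\nu(r)\big).
\]
Sum this over the height functions of a type for which $\pi_\nu(r)=\pi_*(r)$.
For either type $\|x\|^2\le\sum_\nu\nu(x)^2$, so the proposition follows. \qed

\medskip\noindent
\emph{Proof of Theorem \ref{t:main}.}
(I) The function $E^0_\omega Y_n^2$ depends on finitely many edges, and
$\pi^p_*(r)$ is continuous in $p$. So the bound of Proposition \ref{p:walk}
passes to any IIC measure, with $p=p_c$ on the right. By Theorem \ref{t:arm},
for each of the measures in the statement,
\[
\bQ\big[E^0_\omega Y_n^2\big]\le C(r^2+nr^{-\alpha}).
\]
Take $r=\lceil n^{1/(2+\alpha)}\rceil$.

(II) By (I) and Markov's inequality, each of the events
\[
\{Y_{2n}>n^{1/2-\gamma/4}\},\qquad
\{E^0_\omega Y_{2n}^2>\tfrac12n^{1-\gamma/2}\}
\]
has probability at most $Cn^{-\gamma/2}$ under $d\bQ\,dP^0_\omega$. These bounds
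are summable over $n=2^j$. The Borel--Cantelli lemma and the monotonicity of
$Y_n$ give (a). They also show that, for $\bQ$-a.e.\ $\omega$ and all large $n$,
\begin{equation}\label{e:quenched}
E^0_\omega Y_n^2\le\tfrac12n^{1-\gamma/2}.
\end{equation}

Since $\tau_R>R$ and $Y_{\tau_R}>R$, (a) gives $R\le\tau_R^{1/2-\gamma/4}$ for
large $R$. As $2/(1-\gamma/2)\ge2+\gamma$, this proves (b).

Finally let $B=B(n^{1/2-\gamma/4})$. By (\ref{e:quenched}),
$P^0_\omega(X_n\in B)\ge1/2$ for large $n$. The Cauchy--Schwarz inequality gives
\[
\tfrac14\le\Big(\sum_{y\in B}p^\omega_n(0,y)\mu_y\Big)^2
\le2d\,|B|\;p^\omega_{2n}(0,0),
\]
which is (c). \qed

\end{document}
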